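\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\p}{\mathfrak p}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\depth}{\operatorname{depth}}
\newcommand{\ra}{\rightarrow}

\begin{document}

\title[Depth at large primes]{Depth and central essential cohomology of $p$--groups at large primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $P$ be a finite $p$--group and $H^*(P)$ its mod $p$ cohomology ring. By a theorem of Duflot, the depth of $H^*(P)$ is at least the rank of the center of $P$. We prove that equality holds for \emph{every} $P$ as soon as $p$ exceeds a constant depending only on the $p$--rank of $P$.

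For such primes, $H^*(P)$ is therefore Cohen--Macaulay exactly when all elements of order $p$ are central, and Carlson's depth conjecture holds. The associated primes of $H^*(P)$ can also be listed: they correspond to the conjugacy classes of elementary abelian subgroups $V$ with $V=\Omega_1Z(C_P(V))$.

A second method gives small bounds on $p$, independent of the rank, for suitable quotients of torsion free nilpotent groups. It produces essential cohomology in all groups of class two and exponent $p\geq 5$, and in the Sylow $p$--subgroups of $GL_m(\F_{p^f})$ for $p\geq 2m-1$. It also shows that no nonabelian group of exponent $p\geq 5$ has Cohen--Macaulay cohomology.
\end{abstract}

\maketitle

\section{Introduction}

Let $p$ be a prime. Throughout, homology and cohomology have coefficients in $\F_p$ unless others are shown. For a finite $p$--group $P$, write $r(P)$ for the largest rank of an elementary abelian subgroup, $C(P)$ for the largest central elementary abelian subgroup, and $c(P)$ for the rank of $C(P)$. Theorems of Duflot \cite{duflot} and Quillen \cite{quillen} give
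\[ c(P)\ \leq\ \depth H^*(P)\ \leq\ \dim H^*(P)\ =\ r(P). \]

Quillen's theorem reads the dimension off the group, and it is a long-standing problem to do the same for the depth. As Kuhn points out in \cite[\S 2.1]{k2}, no group theoretic criterion has been known for the depth to equal either bound. The bounds coincide when $P$ is \emph{$p$--central}, that is, when its elements of order $p$ are all central. Beyond this case, what is known comes from computer calculation \cite{gk} and from special families. These include wreath products (Carlson and Henn \cite{ch}), extraspecial groups (Minh \cite{minh}, for odd $p$), and certain groups of maximal class (Garaialde Oca\~na, Gonz\'alez-S\'anchez and Guerrero S\'anchez \cite{ggg}). Carlson \cite{carlson} asked whether the depth is always the dimension of an associated prime. Dai, Deng, Shi, Wu and Yang \cite{dai} recently found a counterexample of order $128$.

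In his study of the Henn--Lannes--Schwartz detection numbers, Kuhn \cite{k1} isolated the \emph{central essential cohomology}
\[ Cess^*(P)=\ker\Big\{H^*(P)\ra \prod_{U} H^*(C_P(U))\Big\}, \]
where $U$ runs over the elementary abelian subgroups that properly contain $C(P)$. The detection number $d_0(P)$ is computed from these ideals for the centralizers in $P$. Moreover, $Cess^*(P)\neq 0$ if and only if the depth equals $c(P)$ \cite{carlson,green,k1}. This leaves the question of when $Cess^*(P)$ is nonzero.

Our main theorem answers this question in each rank for all but finitely many primes: \emph{it is always nonzero}. So Duflot's bound can be strict only when $p$ is small compared with the rank. No assumption is made on the order, exponent or class of the group.

The proof uses the action of the center on $BP$, as do Broto and Henn \cite{bh} and Kuhn \cite{k1}. They exploit its effect in high degrees, where it produces regular sequences. We look in degrees below $2p$, where it makes homology into a module over a polynomial ring. Classes that come from proper centralizers turn out to be torsion in this module. Being torsion passes from a group to its subgroups of index $p$, with estimates that do not involve $p$. But a theorem of Symonds \cite{symonds} supplies a subgroup, a bounded number of steps down, whose homology is not torsion.

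The constant that comes out of this argument is computable but enormous. We therefore add a second argument, which applies to fewer groups but needs only that $p$ exceed twice the nilpotency class.

\section{Main Results}

\subsection{Depth at large primes}

\begin{thm}\label{main thm}
For each $r\geq 1$ there is an integer $N(r)$ with the following property. If $p>N(r)$ and $P$ is a finite $p$--group with $r(P)\leq r$, then $Cess^j(P)\neq 0$ for some $j\leq N(r)$, and
\[ \depth H^*(P)=c(P). \]
\end{thm}

A recursive formula for $N(r)$ is given in \S\ref{proof subsection}. The dependence on $r$ cannot be removed: see Example~\ref{sharp ex}.

\subsection{Cohen--Macaulay rings and associated primes}

For $V\leq P$ elementary abelian, let $\p_V$ be the prime ideal of classes in $H^*(P)$ with nilpotent restriction to $V$.

\begin{cor}\label{main cor}
Let $P$ be a finite $p$--group with $r(P)\leq r$ and $p>N(r)$.

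\noindent{\bf (a)} $H^*(P)$ is Cohen--Macaulay if and only if $P$ is $p$--central.

\noindent{\bf (b)} The map $V\mapsto \p_V$ is a bijection from the conjugacy classes of elementary abelian subgroups with $V=C(C_P(V))$ to the associated primes of $H^*(P)$.

\noindent{\bf (c)} The depth of $H^*(P)$ is the least dimension of an associated prime. That is, Carlson's depth conjecture holds for $P$.
\end{cor}

Adem and Karagueuzian \cite{ak} proved that a $p$--group is $p$--central if and only if its cohomology is Cohen--Macaulay \emph{and} contains a nonzero essential class, meaning one that vanishes on all proper subgroups. Part (a) says that the second condition is redundant at large primes.

\subsection{Groups of small class}

Let $\Gamma^{p^m}$ denote the subgroup of a group $\Gamma$ generated by $p^m$th powers.

\begin{thm}\label{class thm}
Let $\Gamma$ be a finitely generated torsion free nilpotent pro--$p$ group of dimension $n\geq 1$ and class at most $\kappa$, where $p>2\kappa$. Let $P$ be the quotient of $\Gamma$ by an open normal subgroup contained in $\Gamma^p$. Then $H^n(P)$ contains a nonzero essential class, and $\depth H^*(P)=c(P)$.
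\end{thm}

\begin{cor}\label{class two cor}
Let $p\geq 5$, and let $P$ have order $p^n>1$, exponent $p$ and class at most two. Then $H^n(P)$ contains a nonzero essential class, and statements (a), (b) and (c) of Corollary~\ref{main cor} hold for $P$.
\end{cor}

\begin{thm}\label{exponent thm}
Let $p\geq 5$. A finite group of exponent $p$ has Cohen--Macaulay cohomology if and only if it is abelian.
\end{thm}

For extraspecial groups, the existence of essential classes and the failure of the Cohen--Macaulay property are due to Minh \cite{minh}. The last two results are both false for $p=3$.

\subsection{Organization of the paper}

The module structure on homology is set up in \S\ref{module section}. Theorem~\ref{main thm} and Corollary~\ref{main cor} are proved in \S\ref{torsion section}. The results on groups of small class are proved in \S\ref{class section}, and \S\ref{ex section} contains examples.

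\section{Homology as a module over the center}\label{module section}

From now on $p$ is odd.

\subsection{The operators $\partial_e$}

Let $E$ be an elementary abelian $p$--group with dual $E^{\#}$. As a Hopf algebra, $H^*(E)=\Lambda(E^{\#})\otimes S(\beta E^{\#})$ with primitive generators. The Pontryagin algebra $H_*(E)$ is thus the tensor product of an exterior algebra with a divided power algebra $D(E)$. The factor $D(E)$ is the dual of $H^*(E)/\sqrt 0=S(\beta E^{\#})$.

For $e\in E$, let $\partial_e\in D(E)$ be the class of degree $2$ with $\langle \beta\chi,\partial_e\rangle=\chi(e)$ for all $\chi\in E^{\#}$. It is linear in $e$ and natural in $E$. We obtain a map of algebras
\begin{equation}\label{divided}
S(E)\ra D(E)\subseteq H_*(E),
\end{equation}
where $S(E)$ is the symmetric algebra on the classes $\partial_e$. Since $i!\neq 0$ in $\F_p$ for $i<p$, this map is injective in degrees below $2p$. Degrees are always homological, so $|\partial_e|=2$.

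Suppose that $E$ is central in a group $H$, and that $L$ is an $\F_p[H/E]$--module. Multiplication $E\times H\ra H$ makes $H_*(H;L)$ into a module over $H_*(E)$, and so over $S(E)$. For $L=\F_p$ this is dual to the comodule structure of \cite{bh,k1}. The action of $S(E)$ commutes with maps of coefficients, with connecting homomorphisms, and with the maps induced by inclusions of subgroups containing $E$. In particular, Shapiro's isomorphism $H_*(M)\simeq H_*(H;\F_p[H/M])$ is $S(E)$--linear when $E\leq M\leq H$.

Given a finite $p$--group $P$, we put $C=C(P)$ and $R=S(C)$. Then $R$ is an integral domain, and it acts on the homology of every subgroup of $P$ that contains $C$.

\subsection{Groups of bounded rank}

Fix $r\geq 1$, and set
\begin{equation}\label{constants}
s=\tfrac12 r(r+1),\qquad k=s(\lceil \log_2 s\rceil+2),\qquad b(j)=\binom{k+s+j-1}{j}.
\end{equation}
None of these depends on $p$. The function $b$ is positive and nondecreasing.

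If $r(P)\leq r$, then every subgroup of $P$ can be generated by $s$ elements. This is a theorem of Thompson \cite[III.12.3]{huppert}. So the following result applies to $P$ and to all of its subgroups.

\begin{thm}[Symonds {\cite[Thms.~1.2, 3.4, 4.1]{symonds}}]\label{symonds thm}
Let $p$ be odd, and let $H$ be a finite $p$--group whose subgroups can all be generated by $s$ elements.

\noindent{\bf (a)} $\dim H^j(H)\leq b(j)$ for all $j$.

\noindent{\bf (b)} $H$ has a normal subgroup of index at most $p^k$ whose cohomology is the tensor product of an exterior algebra on classes of degree $1$ with a polynomial algebra on classes of degree $2$.
\end{thm}

\begin{lem}\label{base lem}
If $r(P)\leq r$, then there is a subgroup $B$, with $C\leq B\leq P$ and $|P:B|\leq p^k$, such that no nonzero element of $R$ of degree below $2p$ annihilates the generator of $H_0(B)$.
\end{lem}

\begin{proof}
Let $B_1\leq P$ be given by Theorem~\ref{symonds thm}(b), and let $B=B_1C$. If $C'$ is a complement to $B_1\cap C$ in $C$, then $B=B_1\times C'$. So $H^*(B)$ is generated in degrees $1$ and $2$.

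By the Evens--Venkov finiteness theorem, $H^*(C)/\sqrt 0=S(\beta C^{\#})$ is a finite module over the image of $H^*(B)$. This image is generated by linear forms, so it is all of $S(\beta C^{\#})$. Dually, $D(C)\ra H_*(B)$ is injective. The action of $R$ on the generator of $H_0(B)$ is the composite of this map with \eqref{divided}.
\end{proof}

\section{Torsion in homology}\label{torsion section}

In this section $P$ is a finite $p$--group with $r(P)\leq r$.

\subsection{Classes that come from centralizers}

Call $K<P$ a \emph{maximal centralizer} if it is maximal among the subgroups $C_P(u)$ with $u$ a noncentral element of order $p$.

\begin{prop}\label{centralizer prop}
Let $i:K\ra P$ be the inclusion of a maximal centralizer. Then there is an element $1\neq z\in C$ such that
\[ \partial_z^{\,m}\, i_*H_j(K)=0 \quad\text{whenever } \dim H_j(K)\leq m<p. \]
\end{prop}

\begin{proof}
Write $K=C_P(u)$, and let $E=C(K)$, so that $E$ contains $u$ and $C$. As $K$ is a proper subgroup of a $p$--group, there is an element $g\in N_P(K)$ outside $K$. It acts unipotently on $E$, and nontrivially, since it does not commute with $u$. Hence there are $e\in E$ and $1\neq z\in E$ with
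\[ geg^{-1}=ez \qquad\text{and}\qquad gzg^{-1}=z. \]
The centralizer of $z$ contains both $K$ and $g$. By the maximality of $K$, it follows that $z\in C$.

Let $g_*$ be the automorphism of $H_*(K)$ induced by conjugation by $g$. Then $i_*g_*=i_*$, and $g_*(\partial_x h)=\partial_{gxg^{-1}}\,g_*h$ for $x\in E$ and $h\in H_*(K)$. So for $h\in H_j(K)$ and every integer $t\geq 0$,
\[ i_*\big(\partial_e^{\,m}g_*^{-t}h\big)=i_*g_*^{t}\big(\partial_e^{\,m}g_*^{-t}h\big)=i_*\big((\partial_e+t\partial_z)^m h\big). \]
Multiply by $(-1)^{m-t}\binom mt$ and sum over $0\leq t\leq m$. The right side is a polynomial in $t$ of degree at most $m$, so this gives
\[ i_*\big(\partial_e^{\,m}(g_*^{-1}-1)^m h\big)=m!\ \partial_z^{\,m}\, i_*h. \]
The left side is zero, because $g_*$ acts unipotently on $H_j(K)$, which has dimension at most $m$. Finally, $m!\neq 0$ in $\F_p$.
\end{proof}

The next definition keeps track of the degrees of annihilators. Fix an integer $N$. By a \emph{bound} we mean a nondecreasing function $F:\N\ra\N$ with $F(j)\geq j$ for all $j$.

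\begin{defn}
Let $F$ be a bound, and let $C\leq H\leq P$. We say that $H$ is \emph{$F$--torsion} if, for each $j$ with $F(j)\leq N$ and each $h\in H_j(H)$, there is a nonzero homogeneous $\phi\in R$ with
\[ \phi h=0 \qquad\text{and}\qquad j+|\phi|\leq F(j). \]
\end{defn}

\begin{cor}\label{start cor}
Suppose that $p>N$, and that $Cess^j(P)=0$ for all $j\leq N$. Then $P$ is $F_0$--torsion, where $F_0(j)=j+2b(j)^2$.
\end{cor}

\begin{proof}
Let $F_0(j)\leq N$, so that $j\leq N$ and $b(j)<p$. Dualizing the statement $Cess^j(P)=0$, we see that $H_j(P)$ is spanned by the images of the groups $H_j(C_P(U))$ with $U\supsetneq C$ elementary abelian. Each $C_P(U)$ lies in a maximal centralizer. So $H_j(P)$ has a basis $h_1,\dots,h_d$ in which each $h_l$ comes from a maximal centralizer, and $d\leq b(j)$.

By Theorem~\ref{symonds thm}(a) and Proposition~\ref{centralizer prop}, $h_l$ is killed by $\partial_{z_l}^{\,b(j)}$ for some $1\neq z_l\in C$. The product of these $d$ operators is nonzero in $R$, has degree at most $2b(j)^2$, and kills $H_j(P)$.
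\end{proof}

There may be very many maximal centralizers. What matters is that only $b(j)$ of them are needed in degree $j$.

\subsection{Subgroups of index $p$}

Given a bound $F$, define
\[ F'(j)=F(F(j+1)) \qquad\text{and}\qquad F^+(j)=(\underbrace{F'\circ\dots\circ F'}_{b(j)})(j). \]
These are again bounds, and $F\leq F'\leq F^+$.

\begin{prop}\label{descent prop}
Let $C\leq M<H\leq P$ with $|H:M|=p$. If $H$ is $F$--torsion, then $M$ is $F^+$--torsion.
\end{prop}

\begin{proof}
We use the two exact sequences that underlie the Quillen--Venkov lemma \cite{qv}. Let $g$ generate $H/M$, and let $I$ be the augmentation ideal of $\F_p[H/M]$. The sequences are
\begin{gather}
0\ra \F_p\ra \F_p[H/M]\xrightarrow{\ \sigma\ } I\ra 0, \label{seq one}\\
0\ra I\xrightarrow{\ \tau\ } \F_p[H/M]\ra \F_p\ra 0, \label{seq two}
\end{gather}
where $\sigma$ is multiplication by $g-1$ and $\tau$ is the inclusion. Identify $H_*(H;\F_p[H/M])$ with $H_*(M)$. Then $T=\tau_*\sigma_*$ is an $R$--linear endomorphism of $H_*(M)$ of degree zero. It is nilpotent, since $(g-1)^p=0$.

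We first treat the kernel of $T$.

\medskip
\noindent\emph{Claim.} If $h\in H_j(M)$ satisfies $Th=0$, and $F'(j)\leq N$, then $h$ is killed by a nonzero homogeneous $\phi\in R$ with $j+|\phi|\leq F'(j)$.
\medskip

Since $\tau_*\sigma_*h=0$, the long exact sequence of \eqref{seq two} gives a class $h'\in H_{j+1}(H)$ whose boundary is $\sigma_*h$. As $F(j+1)\leq N$, there is a nonzero $\phi_1$ with $\phi_1h'=0$ and $j+1+|\phi_1|\leq F(j+1)$. Thus $\sigma_*(\phi_1h)=0$.

By the long exact sequence of \eqref{seq one}, $\phi_1h$ is the image of a class $h''\in H_{j_1}(H)$, where $j_1=j+|\phi_1|\leq F(j+1)$. Now $F(j_1)\leq F'(j)\leq N$. So there is a nonzero $\phi_2$ with $\phi_2h''=0$ and $j_1+|\phi_2|\leq F'(j)$. The product $\phi=\phi_2\phi_1$ is nonzero, and the claim follows.

Now let $h\in H_j(M)$ be arbitrary, with $F^+(j)\leq N$, and put $m=b(j)$. Then $T^mh=0$, because $\dim H_j(M)\leq m$. For $0\leq l\leq m$ we construct nonzero homogeneous elements $\psi_l\in R$ with
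\[ T^{m-l}\psi_lh=0 \qquad\text{and}\qquad j+|\psi_l|\leq (F')^{\circ l}(j). \]
Take $\psi_0=1$. Suppose that $\psi_l$ is given, with $l<m$. The class $T^{m-l-1}\psi_lh$ is in the kernel of $T$, and its degree $j'$ satisfies $F'(j')\leq (F')^{\circ(l+1)}(j)\leq N$. Let $\phi$ be the annihilator provided by the claim, and set $\psi_{l+1}=\phi\psi_l$. In the end, $\psi_mh=0$ and $j+|\psi_m|\leq F^+(j)$.
\end{proof}

\subsection{Proof of Theorem~\ref{main thm}}\label{proof subsection}

With $k$ and $b$ as in \eqref{constants}, define
\[ F_0(j)=j+2b(j)^2,\qquad F_{l+1}=F_l^+,\qquad N=N(r)=F_k(0). \]
This number depends only on $r$. It is at least $2$, so a prime $p>N$ is odd.

Let $p>N$, and suppose that $Cess^j(P)=0$ for all $j\leq N$. By Corollary~\ref{start cor}, $P$ is $F_0$--torsion. Let $B$ be the subgroup of Lemma~\ref{base lem}, and choose a chain
\[ P=P_0>P_1>\dots>P_l=B \]
in which each subgroup has index $p$ in the previous one. Then $l\leq k$, and all these subgroups contain $C$. By Proposition~\ref{descent prop}, $B$ is $F_l$--torsion.

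Since $F_l(0)\leq N$, the generator of $H_0(B)$ is killed by a nonzero element of $R$ of degree at most $N<2p$. This contradicts Lemma~\ref{base lem}. Hence $Cess^j(P)\neq 0$ for some $j\leq N$.

Carlson's theorem \cite{carlson} says that, if $\depth H^*(P)\geq d$, then $H^*(P)$ is detected on the centralizers of the elementary abelian subgroups of rank $d$. Such a subgroup $V$ of rank $c(P)+1$ has $C_P(V)=C_P(VC)$ with $VC\supsetneq C$. So $Cess^*(P)\neq 0$ forces $\depth H^*(P)\leq c(P)$, and Duflot's bound gives equality. \qed

\subsection{Proof of Corollary~\ref{main cor}}\label{cor subsection}

We use only that $\depth H^*(K)=c(K)$ for each centralizer $K=C_P(V)$ of an elementary abelian subgroup. This holds because $r(K)\leq r$.

For (a), note that $c(P)=r(P)$ if and only if $P$ is $p$--central.

For (b), we recall three facts. Every associated prime of $H^*(P)$ has the form $\p_V$ \cite{duflot2}. The prime $\p_V$ has dimension equal to the rank of $V$, and determines $V$ up to conjugacy \cite{quillen}. Finally, $\p_V$ is associated if and only if $\depth H^*(C_P(V))$ equals the rank of $V$; this is due to Okuyama \cite{okuyama}, see also \cite{cameron}. Here that depth is the rank of $C(C_P(V))$, a group which contains $V$. This proves (b).

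Every $V$ occurring in (b) contains $C(P)$, and $C(P)$ itself occurs. This proves (c). \qed

\section{Groups of small class}\label{class section}

The idea of this section is to extend the top cohomology class of $\Gamma$ to a finite quotient, by a count of weights. The filtration is of the kind introduced by Jennings \cite{jennings} and Lazard \cite{lazard}. Its use in cohomology goes back to May \cite{may}.

\subsection{A filtration of the group algebra}

Let $\Gamma$ be a finitely generated torsion free nilpotent pro--$p$ group of dimension $n$ and class at most $\kappa$. For now we assume only that $\kappa<p$.

Let $\Gamma_i$ be the isolator of the $i$th term of the lower central series. Then $[\Gamma_i,\Gamma_j]\leq\Gamma_{i+j}$, and the layers $\Gamma_i/\Gamma_{i+1}$ are free $\Z_p$--modules of total rank $n$. So $\Gamma$ is built from $n$ copies of $\Z_p$ by central extensions, and its continuous cohomology satisfies $H^n(\Gamma)\simeq\F_p$. Let $Q_m=\Gamma/\Gamma^{p^m}$. By the Lazard correspondence \cite{lazard}, $|Q_m|=p^{mn}$.

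Choose elements $g_1,\dots,g_n$ that lift bases of the layers. Put $\epsilon=1/(2p)$, and let $w_l=i-\epsilon$ when $g_l$ belongs to the $i$th layer. Let $J^w\subseteq\F_p[Q_m]$ be the span of the products $(h_1-1)\cdots(h_t-1)$ with $h_a\in\Gamma_{i_a}$, $1\leq i_a\leq\kappa$ and $\sum_a(i_a-\epsilon)\geq w$. This is a finite multiplicative filtration. Let $x_l$ be the class of $g_l-1$ in weight $w_l$ of the associated graded algebra.

\begin{lem}\label{gr lem}
{\bf (a)} $\gr\F_p[Q_m]=\F_p[x_1,\dots,x_n]/(x_1^{p^m},\dots,x_n^{p^m})$.

\noindent{\bf (b)} Let $M$ be a maximal subgroup of $Q_1$, and give $\F_p[M]$ the induced filtration. The $g_l$ can be chosen and numbered so that $g_1$ belongs to a layer $i$ with $\Gamma_i\not\leq\Phi(\Gamma)$, and
\[ \gr\F_p[M]=\F_p[x_2,\dots,x_n]/(x_2^p,\dots,x_n^p). \]
\end{lem}

\begin{proof}
(a) For $h\in\Gamma_i$ and $h'\in\Gamma_j$, we have $hh'-h'h=h'h([h,h']-1)$. This has weight at least $i+j-\epsilon$, which exceeds $(i-\epsilon)+(j-\epsilon)$. So the graded algebra is commutative. The identity
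\[ hh'-1=(h-1)+(h'-1)+(h-1)(h'-1) \]
shows that it is generated by the $x_l$, and clearly $x_l^{p^m}=0$. There are no further relations, since the dimension is $p^{mn}$.

(b) Let $\lambda:\Gamma\ra\Z/p$ define $M$, and let $i$ be maximal with $\lambda(\Gamma_i)\neq 0$. Choose the basis of the $i$th layer so that exactly one member, $g_1$, lies outside $\ker\lambda$. Multiply the basis elements of the earlier layers by powers of $g_1$ to put them in $\ker\lambda$. Then $\gr\F_p[M]$ contains the subalgebra generated by $x_2,\dots,x_n$. Both have dimension $p^{n-1}$.
\end{proof}

\subsection{Extending the top class}

The cohomology of $\gr\F_p[Q_1]$ is
\[ \Lambda(u_1,\dots,u_n)\otimes\F_p[v_1,\dots,v_n], \]
where $u_l$ has degree $1$ and weight $w_l$, and $v_l$ has degree $2$ and weight $pw_l$. Let $W=w_1+\dots+w_n$. Call a monomial in the $u_l$ and $v_l$ \emph{heavy} if its weight is greater than $W$.

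\begin{prop}\label{weight prop}
Assume the following.

\noindent{\bf (i)} Every monomial of degree $n+1$ is heavy.

\noindent{\bf (ii)} If $g_l$ belongs to a layer $i$ with $\Gamma_i\not\leq\Phi(\Gamma)$, then every monomial of degree $n$ not involving $u_l$ is heavy.

\noindent Then $H^n(Q_1)$ contains an essential class whose inflation to $\Gamma$ is nonzero.
\end{prop}

\begin{proof}
Let $G$ be one of the groups $Q_m$, or a maximal subgroup of $Q_1$. Its normalized cochains of degree $j$ are the linear forms on $I^{\otimes j}$, where $I$ is the augmentation ideal. Let $X_w(G)$ be the subcomplex of forms that vanish on tensors of total weight greater than $w$. This is an increasing, exhaustive filtration, indexed by $\epsilon\N$. Its associated graded complex computes the cohomology of $\gr\F_p[G]$.

Let $X_w(\Gamma)$ be the colimit of the $X_w(Q_m)$. These complexes exhaust the normalized continuous cochains of $\Gamma$. By Lemma~\ref{gr lem}(a), the associated graded complex has cohomology $\Lambda(u_1,\dots,u_n)$. This is concentrated in weights at most $W$. Hence
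\[ H^n(X_W(\Gamma))\simeq H^n(\Gamma)\simeq \F_p. \]

On the cohomology of the graded complexes, inflation from $Q_1$ to $\Gamma$ is onto, with kernel the ideal $(v_1,\dots,v_n)$. So the mapping cone of $X_W(Q_1)\ra X_W(\Gamma)$ has a finite filtration whose graded cohomology in degree $n$ is the part of this ideal of degree $n+1$ and weight at most $W$. That part is zero by (i). Thus there is a cocycle $\zeta\in X_W(Q_1)$ of degree $n$ that maps to a generator of $H^n(\Gamma)$.

Let $M$ be a maximal subgroup of $Q_1$. The restriction of $\zeta$ lies in $X_W(M)$. By Lemma~\ref{gr lem}(b) and (ii), the graded cohomology of this complex vanishes in degree $n$. So $H^n(X_W(M))=0$, and $\zeta$ restricts to a coboundary.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{class thm}]
Each monomial in (i) or (ii) has degree at least $n$, and has $t\geq1$ factors of the form $v_l$. It therefore omits at most $2t$ of the $u_l$. As $p\geq 2\kappa+1$, its weight is at least
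\[ W-2t\kappa+tp(1-\epsilon)=W+t\big(p-\tfrac12-2\kappa\big)>W. \]
So Proposition~\ref{weight prop} applies, and provides a class $\zeta\in H^n(Q_1)$.

The map $\Gamma\ra Q_1$ factors through $P$, so the inflation of $\zeta$ to $P$ is nonzero. It is essential, because every maximal subgroup of $P$ is the preimage of a maximal subgroup of $Q_1$. Essential classes lie in $Cess^*(P)$, so the depth is $c(P)$, as in \S\ref{proof subsection}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{class two cor}]
Under the Lazard correspondence, $P$ is given by an alternating map $V\times V\ra Z$ of $\F_p$--vector spaces, with $Z$ central. Any lift to an alternating map of free $\Z_p$--modules satisfies the Jacobi identity. It therefore defines a group $\Gamma$ of class at most two and dimension $n$ with $\Gamma/\Gamma^p\simeq P$, and Theorem~\ref{class thm} applies. It applies to all centralizers in $P$ as well, so the argument of \S\ref{cor subsection} can be repeated.
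\end{proof}

\subsection{Proof of Theorem~\ref{exponent thm}}

Abelian groups have Cohen--Macaulay cohomology. Suppose that $P$ is nonabelian of exponent $p\geq5$, and that $H^*(P)$ is Cohen--Macaulay. Let $K=C_P(V)$ have least order among the nonabelian centralizers of elementary abelian subgroups. By a theorem of Notbohm \cite{notbohm}, $\depth H^*(C_P(V))\geq\depth H^*(P)$. So $H^*(K)$ is Cohen--Macaulay too. Let $Z$ be the center of $K$.

By minimality, $C_K(g)$ is abelian for every $g\in K\setminus Z$. These centralizers are the maximal elementary abelian subgroups of $K$, and any two distinct ones meet in $Z$. They cover $K$, so they are not all conjugate. By \cite{quillen}, the spectrum of $H^{\mathrm{even}}(K)$ thus has at least two components, and any two of them meet in dimension $c(K)$. A Cohen--Macaulay ring is connected in codimension one \cite{hartshorne}. Hence $r(K)=c(K)+1$, and $C_K(g)=\langle g\rangle Z$ for all $g\notin Z$.

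Choose $e\notin Z$ in the second center of $K$, and let $E=\langle e\rangle Z$. The map $g\mapsto[e,g]$ induces an injective homomorphism $\rho:K/E\ra Z$. So $[K,K]\leq E$, and $K$ has class at most three. By Corollary~\ref{class two cor}, the class is exactly three.

Pass to the Lie algebra of $K$. The rule $[a,b]\equiv\omega(a,b)e \pmod Z$ defines a nonzero alternating form $\omega$ on $K/E$. The Jacobi identity reads
\[ \omega(a,b)\rho(c)+\omega(b,c)\rho(a)+\omega(c,a)\rho(b)=0. \]
As $\rho$ is injective and $\omega\neq 0$, this forces $\dim K/E=2$. It follows that $K$ is the product of an elementary abelian group with $K_0=\Gamma/\Gamma^p$, where $\Gamma$ is the free nilpotent pro--$p$ group of class three on two generators. So $H^*(K_0)$ is Cohen--Macaulay. Since $K_0$ is not $p$--central, we will have a contradiction once we find a nonzero essential class in $H^*(K_0)$.

For $p\geq 7$, such a class is given by Theorem~\ref{class thm}. For $p=5$ we check the hypotheses of Proposition~\ref{weight prop} directly. Here $n=5$, the $u_l$ have weights $0.9$, $0.9$, $1.9$, $2.9$, $2.9$, and $W=9.5$. Each $v_l$ has weight at least $4.5$.

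A monomial of degree $6$ has one, two or three factors $v_l$, and its weight is then at least $11.1$, $10.8$ or $13.5$. This gives (i). As $\Gamma_2\leq\Phi(\Gamma)$, condition (ii) concerns only monomials of degree $5$ that omit a $u_l$ of weight $0.9$. These have one or two factors $v_l$, and weight at least $10.2$ or $9.9$. This gives (ii). \qed

\section{Examples}\label{ex section}

\begin{ex}
Let $q=p^f$, and let $U_m(\F_q)$ be the group of upper unitriangular matrices, with $m\geq2$ and $p\geq 2m-1$. Let $\mathcal O$ be the ring of Witt vectors of $\F_q$. Then $\Gamma=U_m(\mathcal O)$ is torsion free, of class $m-1$ and dimension $n=f\binom m2$. Its quotient $U_m(\F_q)$ has exponent $p$ and order $p^n$, so it equals $\Gamma/\Gamma^p$.

By Theorem~\ref{class thm}, $U_m(\F_q)$ has nonzero essential cohomology in degree $n$, and
\[ \depth H^*(U_m(\F_q))=f. \]
When $m=3$, Corollary~\ref{class two cor} also gives the associated primes. There are $q+1$ minimal primes of dimension $2f$, and one embedded prime of dimension $f$.
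\end{ex}

\begin{ex}\label{sharp ex}
The wreath product $\Z/p\wr\Z/p$ has $p$--rank $p$ and cyclic center, and its cohomology has depth $2$ \cite{ch}. So there is no prime at which Duflot's bound is sharp for all $p$--groups.

The extraspecial group of order $27$ and exponent $3$ has Cohen--Macaulay cohomology and no nonzero essential classes \cite{minh}. Thus the condition $p\geq5$ in Corollary~\ref{class two cor} and Theorem~\ref{exponent thm} is best possible.
\end{ex}

\begin{rem}
The function $N(r)$ is surely far larger than necessary. The examples above leave open the possibility that $\depth H^*(P)=c(P)$ whenever $p\geq r(P)+2$, but our methods do not prove this. Nor do they decide whether the classes found in Theorem~\ref{main thm} can be replaced by essential ones.
\end{rem}

\begin{thebibliography}{99}

\bibitem{ak} A.~Adem and D.~Karagueuzian, \emph{Essential cohomology of finite groups}, Comment. Math. Helv. \textbf{72} (1997), 101--109.

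\bibitem{bh} C.~Broto and H.-W.~Henn, \emph{Some remarks on central elementary abelian $p$--subgroups and cohomology of classifying spaces}, Quart. J. Math. \textbf{44} (1993), 155--163.

\bibitem{cameron} J.~C.~Cameron, \emph{On the Duflot filtration for equivariant cohomology rings and applications to group cohomology}, arXiv:1711.05832.

\bibitem{carlson} J.~F.~Carlson, \emph{Depth and transfer maps in the cohomology of groups}, Math. Z. \textbf{218} (1995), 461--468.

\bibitem{ch} J.~F.~Carlson and H.-W.~Henn, \emph{Depth and the cohomology of wreath products}, Manuscripta Math. \textbf{87} (1995), 145--151.

\bibitem{dai} X.~Dai, W.~Deng, Y.~Shi, T.~Wu and Y.~Yang, \emph{An exact counterexample to Carlson's associated-prime depth conjecture from a group of order 128}, arXiv:2607.23732.

\bibitem{duflot} J.~Duflot, \emph{Depth and equivariant cohomology}, Comment. Math. Helv. \textbf{56} (1981), 627--637.

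\bibitem{duflot2} J.~Duflot, \emph{The associated primes of $H^*_G(X)$}, J. Pure Appl. Algebra \textbf{30} (1983), 137--141.

\bibitem{ggg} O.~Garaialde Oca\~na, J.~Gonz\'alez-S\'anchez and L.~Guerrero S\'anchez, \emph{A family of finite $p$--groups satisfying Carlson's depth conjecture}, Math. Nachr. (2022); arXiv:2005.14452.

\bibitem{green} D.~J.~Green, \emph{On Carlson's depth conjecture in group cohomology}, Math. Z. \textbf{244} (2003), 711--723.

\bibitem{gk} D.~J.~Green and S.~A.~King, \emph{The computation of the cohomology rings of all groups of order 128}, J. Algebra \textbf{325} (2011), 352--363.

\bibitem{hartshorne} R.~Hartshorne, \emph{Complete intersections and connectedness}, Amer. J. Math. \textbf{84} (1962), 497--508.

\bibitem{huppert} B.~Huppert, \emph{Endliche Gruppen I}, Springer, 1967.

\bibitem{jennings} S.~A.~Jennings, \emph{The structure of the group ring of a $p$--group over a modular field}, Trans. Amer. Math. Soc. \textbf{50} (1941), 175--185.

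\bibitem{k1} N.~J.~Kuhn, \emph{Primitives and central detection numbers in group cohomology}, Adv. Math. \textbf{216} (2007), 387--442.

\bibitem{k2} N.~J.~Kuhn, \emph{Nilpotence in group cohomology}, Proc. Edinb. Math. Soc. \textbf{56} (2013), 151--175.

\bibitem{lazard} M.~Lazard, \emph{Sur les groupes nilpotents et les anneaux de Lie}, Ann. Sci. \'Ecole Norm. Sup. \textbf{71} (1954), 101--190.

\bibitem{may} J.~P.~May, \emph{The cohomology of restricted Lie algebras and of Hopf algebras}, J. Algebra \textbf{3} (1966), 123--146.

\bibitem{minh} P.~A.~Minh, \emph{Essential cohomology and extraspecial $p$--groups}, Trans. Amer. Math. Soc. \textbf{353} (2001), 1937--1957.

\bibitem{notbohm} D.~Notbohm, \emph{Depth and homology decompositions}, arXiv:0905.4635.

\bibitem{okuyama} T.~Okuyama, \emph{A remark on associated primes in the cohomology algebra of a finite group}, RIMS K\^oky\^uroku \textbf{1679} (2010), 113--117.

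\bibitem{quillen} D.~Quillen, \emph{The spectrum of an equivariant cohomology ring I, II}, Ann. of Math. \textbf{94} (1971), 549--572, 573--602.

\bibitem{qv} D.~Quillen and B.~B.~Venkov, \emph{Cohomology of finite groups and elementary abelian subgroups}, Topology \textbf{11} (1972), 317--318.

\bibitem{symonds} P.~Symonds, \emph{Rank, coclass and cohomology}, Int. Math. Res. Not. (2021); theorem numbers as in arXiv:1902.02888.

\end{thebibliography}

\end{document}
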